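\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true]{hyperref}
\DontPrintSemicolon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Mas}{M^{\mathrm{as}}}
\newcommand{\grid}{\mathcal{T}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\Adj}{Adj}
\DeclareMathOperator{\Out}{Out}

\begin{document}

\title{Approximating All-Pairs Meeting Times in Nearly-Linear Time\\ through Multiscale Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
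\maketitle

\begin{abstract}
We give a nearly-linear time algorithm for the meeting times of random walks. For an undirected graph with $n$ vertices, $m$ edges and weights in $[1,U]$, it runs in time $O(m\eps^{-2}\log^{O(1)}(nU/\eps))$ and assigns to each vertex a vector of dimension $O(\eps^{-2}\log n)$. With high probability, the squared distance between any two of these vectors is within a factor $1\pm\eps$ of the expected time until independent walks from the two vertices meet, whenever that time is finite. The best previous bounds were $O(n^3\log^2 n)$ for exact computation [McAvoy 2026] and $\Ot(mn)$ by applying a Laplacian solver to the product graph. To our knowledge, no subquadratic algorithm was known even for a constant-factor approximation of one meeting time in a sparse graph. We also obtain nearly-linear time approximations of SimRank with decay factor inverse-polynomially close to one, and of the quantities that determine whether a population structure favors cooperation under weak selection.

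The algorithm rests on a structural theorem that holds for every finite Markov chain. Meeting times are determined by a vector of $n$ escape probabilities. We show that this vector satisfies a family of linear equations, one for each vertex and time horizon, whose condition number with respect to entrywise relative error is only logarithmic.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The \emph{meeting time} $M(x,y)$ of two vertices of a graph is the expected number of steps until two independent random walks, started at $x$ and $y$, occupy the same vertex at the same time. In the \emph{asynchronous} version $\Mas(x,y)$, only one walk moves in each step, and it is chosen by a fair coin. Meeting times appear in the analysis of token management protocols~\cite{CTW93} and of coalescing walks and the voter model~\cite{AF02,KMS23}. Their discounted form is the SimRank similarity measure~\cite{JW02}. By a theorem of Allen et al.~\cite{ALC17}, they also decide which strategy is favored by weak selection in an evolutionary game on any graph.

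For a single walk, the corresponding algorithmic questions are well understood. A hitting time is found by solving one Laplacian system, which takes nearly-linear time~\cite{ST14}. Spielman and Srivastava~\cite{SS11} showed that $O(\eps^{-2}\log n)$ such solves give a Euclidean embedding from which every effective resistance, and so every commute time~\cite{CRR96}, can be read off to relative error $\eps$.

For two walks the known algorithms are much slower, because the pair of walks has $n^2$ states. Meeting times solve a linear system with one variable for each pair of vertices~\cite{ALC17,GPB18}. Gaussian elimination on this system takes $O(n^6)$ operations, or $O(n^{4.75})$ with fast matrix multiplication. Recently McAvoy~\cite{McA26} treated the asynchronous system as a Sylvester equation with an unknown diagonal term, and solved it exactly in $O(n^3\log^2n)$ operations. That system is also a grounded Laplacian with $O(mn)$ nonzero entries, so it can be solved to high accuracy in $\Ot(mn)$ time.\footnote{We use $\Ot(\cdot)$ to hide factors polylogarithmic in $n$, the weight bound $U$, $1/\eps$ and, when there is a decay factor $c$, $1/(1-c)$. ``With high probability'' means with probability $1-n^{-C}$ for any desired constant $C$.} All of these methods need $\Omega(n^2)$ time even if only one pair is wanted. Simulating the walks takes time proportional to the answer, which can be of order $n^3$ in an unweighted graph~\cite{KMS23}.

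Work on SimRank suggests a way around the $n^2$ variables. Maehara, Kusumoto and Kawarabayashi~\cite{MKK14} showed that the SimRank matrix is determined by $n$ numbers, called its \emph{diagonal correction}. Tian and Xiao~\cite{TX16} interpreted these numbers as probabilities and estimated them by sampling; see also~\cite{WWY20}. These algorithms are fast for a constant decay factor $c$. However, their cost is polynomial in $1/(1-c)$, and to recover meeting times one must take $1/(1-c)$ larger than the meeting times themselves.

We remove this dependence. As a result, meeting times can be approximated as quickly as in the Spielman--Srivastava algorithm for commute times, up to polylogarithmic factors, and with the same multiplicative guarantee for every pair.

\subsection{Our Results}
\label{sec:results}

Throughout, $G$ is an undirected graph with vertex set $V$, $n\geq2$ vertices, $m$ edges, no isolated vertices, and edge weights in $[1,U]$. Loops are allowed, so lazy walks are included. Our main result is the following.

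\begin{theorem}[Meeting Time Embedding]
\label{thm:main}
Given $G$ and $\eps\in(0,1/2)$, in $\Ot(m\eps^{-2})$ time we can compute vectors $\phi_x\in\R^k$ for $x\in V$, where $k=O(\eps^{-2}\log n)$, such that with high probability
\[
(1-\eps)M(x,y)\leq\norm{\phi_x-\phi_y}_2^2\leq(1+\eps)M(x,y)
\]
for all pairs with $M(x,y)<\infty$. The same statement holds for $\Mas$.
\end{theorem}

We derive this from a discounted version. Let $T$ be the first time $t\geq0$ at which the two walks coincide, and let $T^+$ be the first such time $t\geq1$. For $c\in(0,1)$, with the convention $c^\infty=0$, define
\begin{equation}
\label{eq:defs}
S(x,y)=\E_{x,y}[c^T],\qquad D(x,y)=1-S(x,y),\qquad \nu(x)=\E_{x,x}[1-c^{T^+}].
\end{equation}
Then $S$ is the SimRank matrix and $\nu$ is its diagonal correction.

\begin{theorem}[Discounted Meeting Times]
\label{thm:discounted}
Given $G$, $c\in(0,1)$ and $\eps\in(0,1/2)$, in $\Ot(m\eps^{-2})$ time we can compute a vector $\tilde\nu$ and vectors $\phi_x\in\R^k$, where $k=O(\eps^{-2}\log n)$, such that with high probability, for all $x,y\in V$,
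\[
\tilde\nu(x)=(1\pm\eps)\nu(x)\qquad\text{and}\qquad\norm{\phi_x-\phi_y}_2^2=(1\pm\eps)D(x,y).
\]
\end{theorem}

To state the applications, let $P$ be the transition matrix of the walk and $\pi$ its stationary distribution. The \emph{remeeting time} of $x$ is $\mu(x)=1+\sum_yP(x,y)\Mas(x,y)$. For a connected graph without loops, Allen et al.~\cite{ALC17} showed that the critical benefit-to-cost ratio for cooperation, under death-birth updating and weak selection, equals
\begin{equation}
\label{eq:ratio}
\frac{\alpha-2}{\beta-2},\qquad\text{where}\quad\alpha=\sum_x\pi(x)\mu(x),\quad\beta=\sum_x\pi(x)\mu(x)P^2(x,x).
\end{equation}

\begin{corollary}[Applications]
\label{cor:apps}
Let $G$ be connected. With high probability we can compute the following.
\begin{enumerate}
\item If $G$ is not bipartite: all entries of $M$ within a factor $1\pm\eps$, in $\Ot(n^2\eps^{-2})$ time.
\item If $G$ is not bipartite: the stationary meeting time $\sum_{x,y}\pi(x)\pi(y)M(x,y)$ within a factor $1\pm\eps$, and $\max_{x,y}M(x,y)$ within a factor $2+\eps$, in $\Ot(m\eps^{-2})$ time.
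\item If $G$ has no loops: all remeeting times, $\alpha$ and $\beta$ within a factor $1\pm\eps$, in $\Ot(m\eps^{-2})$ time. This gives the ratio~\eqref{eq:ratio} within a factor $1\pm O(\eps)$ whenever $\beta\geq3$.
\end{enumerate}
\end{corollary}

We count exact operations on real numbers, including square roots. Our running times are polynomial in $1/\eps$, so the earlier methods remain preferable when very high accuracy is needed. Our algorithms also require the graph to be undirected, although the structural results of Sections~\ref{sec:correlation} and~\ref{sec:stability} do not.

\subsection{Overview of Approach}
\label{sec:overview}

The distance $D(x,y)$ is a linear function of $\nu$ with nonnegative coefficients. An entrywise approximation of $\nu$ therefore approximates every $D(x,y)$ to the same relative error, and the main task is to find $\nu$. It is characterized by the $n$ linear equations $S(x,x)=1$. Random sketches can evaluate these equations to additive error $\delta$ at a cost proportional to $\delta^{-2}$. This yields an additive guarantee for $D$, which is not enough, because $D(x,y)$ can be as small as $1-c$.

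\paragraph{Multiscale Equations (Section~\ref{sec:algorithm}):}
We use a larger, redundant system. For each vertex $x$ and horizon $\tau$, we take the equation at $x$ and subtract the discounted average of the equations at the endpoints of a $\tau$-step walk from $x$. After cancellation the result has the form $A_\tau\nu-B_\tau\nu=(1-c^\tau)\one$, where the entries of $A_\tau$ and $B_\tau$ are sums of squares. A sketch evaluates this equation with error $\delta a_\tau(x)$, where $a_\tau=A_\tau\nu$. For short horizons, $a_\tau(x)$ can be much smaller than one.

\paragraph{Correlation and Stability (Sections~\ref{sec:correlation} and~\ref{sec:stability}):}
We prove that errors of this size determine $\nu$ to relative error $O(\delta\log\frac2{1-c})$. The proof follows two walks from $(x,y)$ until they meet. Advancing them by $\tau$ steps costs an error of $\delta(a_\tau(x)+a_\tau(y))$, which we can afford as long as $a_\tau(x)+a_\tau(y)=O(D(x,y))$. The danger is that we may need polynomially many such advances. We rule this out with the inequality
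\[
\Pr\nolimits_{x,y}[T>\tau]\cdot a_\tau(x)\leq2D(x,y).
\]
It says that we can afford to advance the walks until they have met with probability one half. Logarithmically many advances then suffice, provided that the length of each is adapted to the current pair of positions.

\paragraph{Slow Variation and Sketching (Sections~\ref{sec:variation} and~\ref{sec:sketch}):}
There are too many horizons to check them all, and each matrix is a sum over too many times. On an undirected graph, however, transition probabilities at times of a fixed parity in $[t/2,t]$ are very close to a polynomial of logarithmic degree. It follows that polylogarithmically many horizons suffice, and that the sums over time can be estimated by sampling.

\paragraph{Solving the Equations (Section~\ref{sec:algorithm} and Appendix~\ref{sec:regression}):}
Given a constant-factor estimate of $\nu$, we rescale the equations into an $\ell_\infty$ regression problem with logarithmic condition number. We solve it by multiplicative weights with iterative refinement. The estimate comes from a recursive call with $c^2$ in place of $c$.

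\subsection{Paper Outline}

Section~\ref{sec:algorithm} presents the algorithm and proves the results above from five statements whose proofs are deferred. Section~\ref{sec:correlation} proves the correlation inequality, and Section~\ref{sec:stability} uses it to prove the stability theorem. Section~\ref{sec:variation} reduces the number of horizons. Section~\ref{sec:sketch} constructs the sketches and the embedding. Appendices~\ref{sec:powers} and~\ref{sec:regression} adapt two known tools: fast multiplication by powers of $P$, and $\ell_\infty$ regression.

\subsection{Preliminaries}
\label{sec:prelim}

\paragraph{Vectors and Matrices:}
Inequalities, absolute values, squares and square roots of vectors are taken entrywise, and $\circ$ is the entrywise product. Inequalities between matrices are also entrywise. We write $\one$ for the all-ones vector or function, and $a=(1\pm\eps)b$ for $|a-b|\leq\eps b$.

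\paragraph{Random Walks:}
Let $\Adj$ be the weighted adjacency matrix. Its row sums $\deg(x)$ lie in $[1,nU]$ and form the diagonal matrix $\Deg$, and $P=\Deg^{-1}\Adj$. Under $\Pr_{x,y}$ and $\E_{x,y}$, the walks $(X_t)$ and $(Y_t)$ are independent, have transition matrix $P$, and start at $x$ and $y$. By the spectral theorem there are eigenvalues $\theta_i\in[-1,1]$ and an orthonormal basis $(\psi_i)$ with
\begin{equation}
\label{eq:spectral}
P^t(x,y)=\sqrt{\deg(y)/\deg(x)}\sum_i\theta_i^t\psi_i(x)\psi_i(y).
\end{equation}

\paragraph{Concentration:}
We use two standard facts about the subexponential norm $\norm{Z}_{\psi_1}=\inf\{L>0:\E e^{|Z|/L}\leq2\}$; see~\cite[Chapter 2]{Ver18}. First, if $\xi$ is a vector of independent uniform signs, then $(a^\top\xi)^2$ has mean $\norm{a}_2^2$ and subexponential norm $O(\norm{a}_2^2)$. Second, \emph{Bernstein's inequality} says that for $\gamma\leq1$, the average of $k$ independent variables of subexponential norm $O(L)$ is within $\gamma L$ of its mean, except with probability $2e^{-\Omega(\gamma^2k)}$. This covers variables bounded by $L$.

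\paragraph{Linear System Solvers:}
Let $H$ be a positive definite, symmetric, diagonally dominant $n\times n$ matrix with $m$ nonzero entries and condition number at most $K$. Given $b$, the algorithm of Spielman and Teng~\cite{ST14} approximates $H^{-1}b$ to relative Euclidean error $\eta$, with probability $1-p$, in time $m\log^{O(1)}(nK/(\eta p))$.

\section{Main Algorithm}
\label{sec:algorithm}

We first set up the equations, then state the components of the algorithm, and finally prove the results of Section~\ref{sec:results}.

\paragraph{The Diagonal Correction.}
Conditioning on the first step in~\eqref{eq:defs} gives
\begin{equation}
\label{eq:firststep}
D(x,y)=1-c+c\,\E_{x,y}D(X_1,Y_1)\quad(x\neq y),\qquad \nu(x)=1-c+c\,\E_{x,x}D(X_1,Y_1).
\end{equation}
In particular, all of these values lie in $[1-c,1]$. Since $S(x,x)=1$, we can rewrite~\eqref{eq:firststep} as $S=cPSP^\top+\diag(\nu)$, which is the linearization of~\cite{MKK14}. For $u\in\R^V$ define
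\[
W[u]=\sum_{t\geq0}c^tP^t\diag(u)(P^t)^\top,
\]
and let $g[u]$ be the diagonal of $W[u]$. Then $S=W[\nu]$ and $g[\nu]=\one$. Writing $D(x,y)=\frac12(S(x,x)+S(y,y))-S(x,y)$, we obtain
\begin{equation}
\label{eq:Dsquares}
D(x,y)=\frac12\sum_{t\geq0}c^t\sum_z\nu(z)\big(P^t(x,z)-P^t(y,z)\big)^2.
\end{equation}

\paragraph{The Multiscale Equations.}
For an integer $\tau\geq0$ define the nonnegative matrices
\[
A_\tau(x,z)=\sum_{0\leq t<\tau}c^tP^t(x,z)^2,\qquad
B_\tau(x,z)=\sum_{t\geq0}c^{\tau+t}\Var_x\big[P^t(X_\tau,z)\big],
\]
where $\Var_x$ is the variance for a walk started at $x$. Put $R_\tau=A_\tau-B_\tau$ and $a_\tau=A_\tau\nu$.

\begin{lemma}
\label{lem:equations}
For all $u$ and $\tau$ we have $R_\tau u=(I-c^\tau P^\tau)g[u]$. In particular, $R_\tau\nu=(1-c^\tau)\one$ and $B_\tau\nu\leq a_\tau$. Moreover $\nu=a_1\leq a_2\leq\cdots\leq\one$, and
\begin{equation}
\label{eq:atau}
a_\tau(x)=1-c^\tau+c^\tau\,\E_{x,x}D(X_\tau,Y_\tau).
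\end{equation}
\end{lemma}

\begin{proof}
We have $\E_x[P^t(X_\tau,z)^2]=\Var_x[P^t(X_\tau,z)]+P^{\tau+t}(x,z)^2$. Multiplying by $c^{\tau+t}u(z)$ and summing over $t$ and $z$ gives $c^\tau P^\tau g[u]=B_\tau u+g[u]-A_\tau u$, which is the first claim. The next claims follow from $g[\nu]=\one$ and the definition of $A_\tau$. Finally, iterating $S=cPSP^\top+\diag(\nu)$ a total of $\tau$ times and taking the diagonal gives $1=a_\tau(x)+c^\tau\E_{x,x}S(X_\tau,Y_\tau)$.
\end{proof}

We measure errors in the norm $\norm{u}_\nu=\max_x|u(x)|/\nu(x)$, and we set
\[
\kappa=37+12\log_2\frac1{1-c}.
\]
Our structural result, proved in Section~\ref{sec:stability}, bounds the condition number of the equations in this norm.

\begin{theorem}[Stability]
\label{thm:stability}
Let $P$ be any stochastic matrix and let $c\in(0,1)$. If $u\in\R^V$ satisfies $|R_\tau u|\leq\delta a_\tau$ for all $\tau\geq1$, then $\norm{u}_\nu\leq\kappa\delta$.
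\end{theorem}

On undirected graphs only a few horizons are needed. This is proved in Section~\ref{sec:variation}.

\begin{lemma}[Few Horizons]
\label{lem:grid}
In $\Ot(1)$ time we can construct a set $\grid$ of $\Ot(1)$ positive integers, each at most $\Ot(1/(1-c))$, such that for every $u\in\R^V$,
\[
\norm{u}_\nu\leq4\kappa\max_{\tau\in\grid,\,x\in V}\frac{|(R_\tau u)(x)|}{a_\tau(x)}.
\]
\end{lemma}

\paragraph{Algorithmic Components.}
The next two lemmas are proved in Section~\ref{sec:sketch}. The first gives our only access to the dense matrices $A_\tau$ and $B_\tau$. The second turns an estimate of $\nu$ into an embedding.

\begin{lemma}[Sketched Products]
\label{lem:products}
Let $\tau\geq1$ and let $C$ be one of $A_\tau,B_\tau,A_\tau^\top,B_\tau^\top$. Given $u\geq0$ and $\gamma,\eta,p\in(0,1/2)$, we can compute a vector $y$ that satisfies $|y-Cu|\leq\gamma\,Cu+\eta\norm{u}_1\one$ with probability at least $1-p$. The time is $m\gamma^{-2}\log^{O(1)}\frac{nU\tau}{(1-c)\gamma\eta p}$.
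\end{lemma}

\begin{lemma}[Embedding]
\label{lem:embed}
Given $\eps\leq1/4$ and a vector $\tilde\nu$ with $\norm{\tilde\nu-\nu}_\nu\leq\eps$, in $\Ot(m\eps^{-2})$ time we can compute vectors $\phi_x$ of dimension $O(\eps^{-2}\log n)$ such that, with high probability, $\norm{\phi_x-\phi_y}_2^2=(1\pm O(\eps))D(x,y)$ for all $x,y$.
\end{lemma}

The last component is a regression routine, analyzed in Appendix~\ref{sec:regression}. A \emph{$\gamma$-accurate product} with a matrix $R$ is either of two operations: given $\norm{h}_\infty\leq1$, compute $Rh$ to $\ell_\infty$ error $\gamma$; or given $\norm{q}_1\leq1$, compute $R^\top q$ to $\ell_1$ error $\gamma$.

\begin{lemma}[Regression]
\label{lem:regression}
Let $R\in\R^{n'\times n}$ satisfy $\norm{h}_\infty/\bar\kappa\leq\norm{Rh}_\infty\leq\norm{h}_\infty$ for all $h$. Suppose we are given $b=Rh^*$, where $\norm{h^*}_\infty\leq1$, and $\eps\in(0,1/2)$. Then we can find $h$ with $\norm{h-h^*}_\infty\leq\eps$ using $O(\bar\kappa^2\log(2n')\log(1/\eps))$ products that are $\frac{\eps}{32\bar\kappa}$-accurate, with $O(n+n')$ additional time per product.
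\end{lemma}

\begin{algorithm}[ht]
\caption{$\textsc{Correction}(G,c,\eps)$}
\label{alg:correction}
\KwOut{a vector $\tilde\nu$ with $\norm{\tilde\nu-\nu}_\nu\leq\eps$}
\lIf{$c\leq1/2$}{$v\gets\one$}
\lElse{$v\gets\frac32\,\textsc{Correction}(G,c^2,1/3)$}
Construct the set $\grid$ of Lemma~\ref{lem:grid}\;
For each $\tau\in\grid$, use Lemma~\ref{lem:products} to find $\bar a_\tau$ with $8A_\tau v\leq\bar a_\tau\leq9A_\tau v$\;
Define $\bar R((\tau,x),z)=R_\tau(x,z)v(z)/\bar a_\tau(x)$ implicitly, and set $\bar b(\tau,x)=(1-c^\tau)/\bar a_\tau(x)$\;
Solve $\bar Rh=\bar b$ to error $\eps/4$ by Lemma~\ref{lem:regression}, using Lemma~\ref{lem:products} for the products\;
\KwRet{$v\circ h$}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:discounted}]
We run Algorithm~\ref{alg:correction}. Its recursion has depth $O(\log\frac2{1-c})$. We prove its correctness by induction on the depth, assuming that all sketches succeed.

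We first claim that
\begin{equation}
\label{eq:reference}
\nu\leq v\leq4\nu.
\end{equation}
If $c\leq1/2$, this holds because $\nu(x)\in[1/2,1]$. Otherwise, let $\nu'$ be the correction for decay factor $c^2$. Since $1-s\leq1-s^2\leq2(1-s)$ for $s\in[0,1]$, the definition~\eqref{eq:defs} gives $\nu\leq\nu'\leq2\nu$. By induction $\nu'\leq v\leq2\nu'$, and~\eqref{eq:reference} follows.

The entries of $A_\tau v$ are at least $1-c$, and $\norm{v}_1\leq4n$. So Lemma~\ref{lem:products}, with small constant $\gamma$ and $\eta$ a small multiple of $(1-c)/n$, estimates $A_\tau v$ to relative error $1/20$. We take $\bar a_\tau$ to be $8.5$ times this estimate. By~\eqref{eq:reference} and Lemma~\ref{lem:equations},
\begin{equation}
\label{eq:rows}
(A_\tau+B_\tau)v\leq8a_\tau\leq\bar a_\tau\leq36a_\tau.
\end{equation}
Write $\bar R=\bar A-\bar B$, where $\bar A,\bar B\geq0$ are obtained from the matrices $A_\tau,B_\tau$ by the same rescaling. By~\eqref{eq:rows}, the row sums of $\bar A+\bar B$ are at most one, so $\norm{\bar Rh}_\infty\leq\norm{h}_\infty$. By~\eqref{eq:reference}, Lemma~\ref{lem:grid} and~\eqref{eq:rows},
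\[
\norm{h}_\infty\leq\norm{v\circ h}_\nu\leq144\kappa\norm{\bar Rh}_\infty.
\]
The vector $h^*(x)=\nu(x)/v(x)$ satisfies $\bar Rh^*=\bar b$ and $\norm{h^*}_\infty\leq1$. Hence Lemma~\ref{lem:regression} applies with $\bar\kappa=144\kappa$, and its output satisfies $|v\circ h-\nu|\leq(\eps/4)v\leq\eps\nu$.

To implement a $\gamma$-accurate product, split the argument into its positive and negative parts. Apply Lemma~\ref{lem:products} to each part, for each $\tau\in\grid$ and each of $A_\tau,B_\tau$ or their transposes, with parameters $\gamma/2$ and $\eta=\gamma(1-c)/(16n)$. The multiplicative errors total at most $\gamma/2$, because
\[
\norm{(\bar A+\bar B)|h|}_\infty\leq1\qquad\text{and}\qquad\norm{(\bar A+\bar B)^\top|q|}_1\leq1.
\]
Since $v(x)\leq4$ and $\bar a_\tau(x)\geq1-c$, the additive errors total at most $8n\eta/(1-c)=\gamma/2$ in both cases. A product therefore takes $\Ot(m\gamma^{-2})$ time, where $\gamma=\Omega(\eps/\kappa)$.

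There are $\Ot(1)$ sketches in total, each using fresh randomness. By a union bound we can make them all succeed with high probability, and the total time is $\Ot(m\eps^{-2})$. Applying Lemma~\ref{lem:embed} to $\tilde\nu$ and decreasing $\eps$ by a constant factor completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first bound the meeting times. The pair $(X_t,Y_t)$ is a random walk on an undirected graph with vertex set $V\times V$ and weights $\Adj(x,x')\Adj(y,y')$. In the asynchronous case, a move from $(x,y)$ to $(x',y)$ has weight $\Adj(x,x')\deg(y)$, and symmetrically for the other walk. In both graphs the nonzero weights are at least one and the degrees sum to at most $2n^4U^2$. Effective resistances within a component are at most $n^2$. A commute time is the effective resistance times the sum of the degrees in the component~\cite{CRR96}. So all meeting times in a component that meets the diagonal are at most $H=2n^6U^2$, and in the other components they are infinite.

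Suppose $M(x,y)<\infty$. By the Markov property,
\[
\E_{x,y}\binom T2=\sum_{t\geq1}\E_{x,y}[(T-t)_+]\leq H\sum_{t\geq1}\Pr\nolimits_{x,y}[T>t]\leq H\,M(x,y).
\]
Also $T-(1-c)\binom T2\leq\frac{1-c^T}{1-c}\leq T$. Taking $c=1-\eps/H$ gives
\[
(1-\eps)M(x,y)\leq\frac{D(x,y)}{1-c}\leq M(x,y).
\]
We apply Theorem~\ref{thm:discounted} with this $c$ and divide the vectors by $\sqrt{1-c}$.

For the asynchronous version, put $h=\eps/H$ and $P_h=(1-h)I+hP$. This is the walk on $G$ after adding a loop of weight $(1/h-1)\deg(x)$ at each $x$, so the weights stay polynomial in $nU/\eps$. We may work within one component of $G$. There $F=\Mas$ has entries in $[0,H]$, vanishes on the diagonal, and satisfies $F-\frac12(PF+FP^\top)=1$ off the diagonal. Hence, off the diagonal,
\[
F-P_hFP_h^\top=2h(1-h)+h^2(F-PFP^\top)=(1\pm\eps)2h.
\]
Summing this along two independent $P_h$-walks until they meet shows that $F=(1\pm\eps)2hM_h$, where $M_h$ is the meeting time matrix of $P_h$. So it suffices to embed $M_h$. In both cases we finish by decreasing $\eps$ by a constant factor.
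\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
On a connected graph $\Mas$ is finite, and so is $M$ if the graph is not bipartite. Each squared distance takes $O(k)$ time to evaluate, which gives the first part.

For the second part, use $\sum_{x,y}\pi(x)\pi(y)\norm{\phi_x-\phi_y}_2^2=2\sum_x\pi(x)\norm{\phi_x-\bar\phi}_2^2$, where $\bar\phi=\sum_x\pi(x)\phi_x$. Also, $M=\lim_{c\to1}D/(1-c)$ is a metric by Lemma~\ref{lem:cuts} below. So the maximum of any one row of $M$ is at least half the maximum of $M$.

For the third part, the remeeting times need one distance per edge, and the values $P^2(x,x)=\sum_yP(x,y)P(y,x)$ take $O(m)$ time. All coefficients are nonnegative, so relative errors are preserved. If $\beta\geq3$ then $\alpha\geq\beta\geq3$, and subtracting $2$ from either number increases its relative error by a factor of at most three.
\end{proof}

\section{A Correlation Inequality for Two Walks}
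\label{sec:correlation}

In this section and the next, $P$ is an arbitrary stochastic matrix. By~\eqref{eq:atau}, $a_\tau(x)$ measures how far apart two walks from $x$ are after $\tau$ steps. We show that it can be much larger than $D(x,y)$ only if walks from $x$ and $y$ have probably met by then.

\begin{lemma}[Correlation Inequality]
\label{lem:correlation}
For all $x\neq y$ and $\tau\geq1$ we have $\Pr_{x,y}[T>\tau]\cdot a_\tau(x)\leq2D(x,y)$. In addition, $a_1(x)\leq2D(x,y)$.
\end{lemma}

The proof has two pieces. The first writes $D$ as an average of cut metrics. It is the usual duality between coalescing walks and the voter model~\cite{Lig85}.

\begin{lemma}
\label{lem:cuts}
There is a random function $f:V\to\{0,1\}$ with $D(x,y)=2\,\E|f(x)-f(y)|$ for all $x,y$. In particular, $D$ satisfies the triangle inequality.
\end{lemma}

\begin{proof}
Let $F_1,F_2,\ldots$ be random maps from $V$ to $V$ whose values are all independent, with $F_t(x)$ distributed as $P(x,\cdot)$. Independently, choose an integer $L\geq0$ with $\Pr[L\geq t]=c^t$ and a uniformly random function $\sigma:V\to\{0,1\}$. Let $f(x)=\sigma(F_L(\cdots F_1(x)\cdots))$.

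The images of $x$ and $y$ move as independent walks until they meet, and stay together afterwards. So they differ after $L$ maps with probability $\Pr[T>L]=D(x,y)$. In that case $\sigma$ separates them with probability $1/2$.
\end{proof}

The second piece treats a single cut. It is related to the negative correlation of coalescing walks~\cite{BK00}, and it uses positive semidefiniteness in the spirit of Liggett's comparison inequality~\cite[Chapter VIII]{Lig85}.

\begin{lemma}
\label{lem:onecut}
For every $f:V\to\{0,1\}$, all $x,y$ and all $\tau$,
\[
\Pr\nolimits_{x,y}[T>\tau]\cdot\E_{x,x}|f(X_\tau)-f(Y_\tau)|\leq2\,\E_{x,y}\big[|f(X_\tau)-f(Y_\tau)|;\,T>\tau\big].
\]
\end{lemma}

\begin{proof}
Let $p=(P^\tau f)(x)$, so that $\E_{x,x}|f(X_\tau)-f(Y_\tau)|=2p(1-p)$. Replacing $f$ by $1-f$ if necessary, assume $p\leq1/2$. The claim is trivial for $p=0$, so assume $p>0$. Put
\[
q=\Pr\nolimits_{x,y}[T>\tau,\ f(X_\tau)\neq f(Y_\tau)],\qquad r=\Pr\nolimits_{x,y}[T>\tau,\ f(X_\tau)=f(Y_\tau)].
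\]
Consider $Z=(f(X_\tau)-p)(f(Y_\tau)-p)$. Its two factors are independent and the first has mean zero, so $\E_{x,y}Z=0$.

On the event $T\leq\tau$, conditioned on the history up to time $T$, the two factors are independent and identically distributed. So this event contributes a nonnegative amount to $\E_{x,y}Z$. On the event $T>\tau$, we have $Z\geq p^2$ if the two values of $f$ agree, and $Z=-p(1-p)$ if they differ. Therefore $0\geq rp^2-qp(1-p)$, which rearranges to $(r+q)p\leq q$. The left side of the lemma is $(r+q)\cdot2p(1-p)\leq2q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:correlation}]
Let $s=\Pr_{x,y}[T>\tau]$. Averaging Lemma~\ref{lem:onecut} over the function $f$ of Lemma~\ref{lem:cuts}, and then using~\eqref{eq:atau}, gives
\[
s\,a_\tau(x)\leq s(1-c^\tau)+2c^\tau\,\E_{x,y}[D(X_\tau,Y_\tau);\,T>\tau].
\]
On the other hand, the Markov property at time $\tau$ gives
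\begin{equation}
\label{eq:super}
D(x,y)\geq\E_{x,y}[1-c^T;\,T>\tau]=s(1-c^\tau)+c^\tau\,\E_{x,y}[D(X_\tau,Y_\tau);\,T>\tau].
\end{equation}
These two inequalities prove the first claim.

For the second, let $X_1,X_1'$ be independent steps from $x$ and let $Y_1$ be an independent step from $y$. By the triangle inequality, $\E D(X_1,X_1')\leq2\,\E D(X_1,Y_1)$. Now~\eqref{eq:firststep} gives $a_1(x)=\nu(x)\leq2D(x,y)$.
\end{proof}

\section{Stability of the Multiscale Equations}
\label{sec:stability}

Here we prove Theorem~\ref{thm:stability}. Fix $u$ as in that theorem, and write $W=W[u]$, $g=g[u]$ and $r_\tau=R_\tau u$. The hypothesis $|r_\tau|\leq\delta a_\tau$ also holds for $\tau=0$, where both sides vanish. Define
\[
\Delta(x,y)=\tfrac12\big(g(x)+g(y)\big)-W(x,y).
\]
This is the change in the right side of~\eqref{eq:Dsquares} when $u$ is added to $\nu$. We will bound $\Delta$ relative to $D$ and then recover $u$ from $\Delta$.

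For a function $F$ on $V\times V$, let
\[
(Q_\tau F)(x,y)=c^\tau\,\E_{x,y}[F(X_\tau,Y_\tau);\,T>\tau].
\]
These operators preserve nonnegativity and satisfy $Q_\tau Q_1=Q_{\tau+1}$. By~\eqref{eq:super}, $Q_\tau D\leq D$.

\subsection{Error over One Horizon}

\begin{lemma}
\label{lem:onehorizon}
For all $x,y$ and $\tau\geq1$,
\[
|\Delta(x,y)|\leq\delta\big(a_\tau(x)+a_\tau(y)\big)+(Q_\tau|\Delta|)(x,y).
\]
\end{lemma}

\begin{proof}
All expectations are under $\E_{x,y}$. Off the diagonal we have $W=cPWP^\top$. Stopping the walks at time $\min(T,\tau)$ therefore gives
\[
W(x,y)=\E[c^Tg(X_T);\,T\leq\tau]+(Q_\tau W)(x,y).
\]
By Lemma~\ref{lem:equations}, $c^jP^jg=g-r_j$ for all $j\geq0$. We use this once with $j=\tau$, and once at time $T$ with $j=\tau-T$, to get
\[
g(x)=r_\tau(x)+\E\big[c^T(g-r_{\tau-T})(X_T);\,T\leq\tau\big]+c^\tau\E[g(X_\tau);\,T>\tau].
\]
The same identity holds for $y$ and the walk $Y$, and $X_T=Y_T$. Averaging the two identities and subtracting the one for $W$ gives
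\begin{equation}
\label{eq:Delta}
\Delta(x,y)=\tfrac12\big(r_\tau(x)+r_\tau(y)\big)-\E[c^Tr_{\tau-T}(X_T);\,T\leq\tau]+(Q_\tau\Delta)(x,y).
\end{equation}

The first term of~\eqref{eq:Delta} has absolute value at most $\frac\delta2(a_\tau(x)+a_\tau(y))$. For the second term, observe that $a_j(z)=\E_{z,z}\sum_{t<j}c^t\nu(X_t)\one[X_t=Y_t]$. By the strong Markov property,
\begin{align*}
\E[c^Ta_{\tau-T}(X_T);\,T\leq\tau]
&=\E\sum_{t<\tau}c^t\nu(X_t)\one[X_t=Y_t]\\
&=\sum_{t<\tau}c^t\sum_z\nu(z)P^t(x,z)P^t(y,z)\leq\tfrac12\big(a_\tau(x)+a_\tau(y)\big).
\end{align*}
The last step uses $ab\leq(a^2+b^2)/2$. So the second term obeys the same bound as the first.
\end{proof}

\subsection{Accumulating the Errors}

\begin{lemma}
\label{lem:accumulate}
We have $|\Delta|\leq(\kappa-1)\delta D$.
\end{lemma}

\begin{proof}
Both sides vanish on the diagonal. For $x\neq y$, let $\tau=\tau(x,y)$ be the smallest integer $\tau\geq1$ with $(Q_{\tau+1}\one)(x,y)\leq1/2$. It exists because $c<1$. By minimality, either $\tau=1$ or $\Pr_{x,y}[T>\tau]>1/2$. In both cases Lemma~\ref{lem:correlation}, applied to $(x,y)$ and to $(y,x)$, gives
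\[
a_\tau(x)+a_\tau(y)\leq8D(x,y).
\]
Lemmas~\ref{lem:correlation} and~\ref{lem:onehorizon} with horizon one also give $|\Delta|\leq4\delta D+Q_1|\Delta|$ at all pairs. We use Lemma~\ref{lem:onehorizon} with horizon $\tau$ and then this inequality. At the pair $(x,y)$ we obtain
\[
|\Delta|\leq8\delta D+Q_\tau\big(4\delta D+Q_1|\Delta|\big)\leq12\delta D+Q_{\tau+1}|\Delta|.
\]

Define an operator $Q$ by $(QF)(x,y)=(Q_{\tau(x,y)+1}F)(x,y)$ for $x\neq y$, and $(QF)(x,x)=0$. It preserves nonnegativity and satisfies
\[
|\Delta|\leq12\delta D+Q|\Delta|,\qquad Q\one\leq\tfrac12\one,\qquad QD\leq D.
\]
Since $D\leq\one$, we have $Q^jD\leq\min(D,2^{-j})$. Also $Q^j|\Delta|\to0$. Iterating the first inequality gives, off the diagonal,
\[
|\Delta|\leq12\delta\sum_{j\geq0}\min(D,2^{-j})\leq12\delta D\big(3+\log_2(1/D)\big).
\]
Here at most $1+\log_2(1/D)$ indices have $2^{-j}>D$, and the remaining terms sum to at most $2D$. The lemma follows because $D\geq1-c$ off the diagonal.
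\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
The diagonal of the identity $W=cPWP^\top+\diag(u)$ reads $u(x)=g(x)-c\,\E_{x,x}W(X_1,Y_1)$. Since $r_1=g-cPg$, this is the same as
\[
u(x)=r_1(x)+c\,\E_{x,x}\Delta(X_1,Y_1).
\]
By the hypothesis for $\tau=1$, Lemma~\ref{lem:accumulate} and~\eqref{eq:firststep},
\[
|u(x)|\leq\delta\nu(x)+(\kappa-1)\delta\,c\,\E_{x,x}D(X_1,Y_1)\leq\kappa\delta\nu(x).\qedhere
\]
\end{proof}

\section{Slow Variation in Time}
\label{sec:variation}

We now return to undirected graphs, where $P$ has real eigenvalues. We use this to prove Lemma~\ref{lem:grid} and to construct a distribution for sampling times. Both arguments concern the following class of sequences.

\begin{definition}[Tame Sequence]
For $K\geq1$, a function $f:\{0,\ldots,N\}\to\R$ is \emph{$K$-tame} if it is a finite sum $f(t)=\sum_i\alpha_i\theta_i^t\vartheta_i^{N-t}$ with $\theta_i,\vartheta_i\in[-1,1]$ and $\sum_i|\alpha_i|\leq K$. Here $0^0=1$.
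\end{definition}

The constants $K$ add under sums and multiply under products, and they are unchanged by the reflection $t\mapsto N-t$. By~\eqref{eq:spectral} and the Cauchy--Schwarz inequality, for any fixed $j\geq0$ the sequences $P^{j+t}(x,y)$ and $P^{j+N-t}(x,y)$ are $\sqrt{nU}$-tame.

The next lemma uses the classical argument that bounds a polynomial between the points of a grid; see~\cite{EZ64}.

\begin{lemma}
\label{lem:norming}
Let $f$ be $K$-tame on $\{0,\ldots,N\}$, and let $d\geq1$ and $1\leq t\leq N/2$ be integers. Let $Z$ be a set of integers in $I=[t/2,t]$, all with the parity of $t$, such that every point of $I$ is within distance $t/(8d^2)$ of $Z$. Then
\[
|f(t)|\leq2\max_{s\in Z}|f(s)|+2K3^{-d}.
\]
\end{lemma}

\begin{proof}
Terms with $\theta_i=0$ or $\vartheta_i=0$ vanish at the integers of $I$. For any other term, at integers $s$ with the parity of $t$ we have $\theta_i^s\vartheta_i^{N-s}=\pm h_i(s)$ with a fixed sign, where $h_i(\zeta)=|\theta_i|^\zeta|\vartheta_i|^{N-\zeta}$. This function is entire and bounded by one on the strip $0\leq\mathrm{Re}\,\zeta\leq N$.

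The strip contains the disc with center $3t/4$ and radius $3t/4$, and $I$ lies within distance $t/4$ of that center. By Cauchy's estimate, the Taylor polynomial of degree $d$ approximates $h_i$ on $I$ to error $\sum_{j>d}3^{-j}=3^{-d}/2$. So there is a real polynomial $p$ of degree at most $d$ that is within $e=K3^{-d}/2$ of $f$ on $Z\cup\{t\}$.

Markov's inequality for polynomials says that $\max_I|p'|\leq(2d^2/|I|)\max_I|p|=(4d^2/t)\max_I|p|$. By the assumption on $Z$, it follows that $\max_Z|p|\geq\frac12\max_I|p|$. Hence $|f(t)|\leq2\max_Z|p|+e\leq2\max_Z|f|+3e$.
\end{proof}

\subsection{Reducing the Number of Horizons}

\begin{proof}[Proof of Lemma~\ref{lem:grid}]
Let $\eta=(1-c)/(2\kappa)$ and $K=2n\sqrt{nU}$. Let $N\geq2$ be the smallest power of two with $2c^N\leq\eta$, and let $d$ be the smallest positive integer with $2K3^{-d}\leq\eta$. Define
\[
\grid=\big\{i2^j+e:\ 0\leq i<16d^2,\ j\geq1,\ e\in\{0,1\}\big\}\cap[1,N],
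\]
where $i$ and $j$ are integers. This set has $O(d^2\log N)$ elements. It contains $N$, and it contains every integer in $[1,N]$ that is less than $16d^2$.

By scaling, assume $\norm{u}_\nu=1$, and let $\delta$ be the maximum in the statement. Then $|g[u]|\leq g[\nu]=\one$. Fix $x$. By Lemma~\ref{lem:equations}, the sequence
\[
f(\tau)=(R_\tau u)(x)=g[u](x)-c^\tau\sum_yP^\tau(x,y)g[u](y)
\]
is $K$-tame on $\{0,\ldots,2N\}$. We claim that $|f(\tau)|\leq2\delta a_\tau(x)+\eta$ for all $\tau\geq1$.

This is immediate for $\tau\in\grid$. For $\tau>N$ we have $|f(\tau)|\leq|f(N)|+2c^N\leq\delta a_\tau(x)+\eta$, since $a_\tau$ is nondecreasing in $\tau$. In the remaining case $16d^2\leq\tau\leq N$. Choose $j\geq1$ with $\tau/(16d^2)<2^j\leq\tau/(8d^2)$, and let $e\in\{0,1\}$ be the parity of $\tau$. The integers in $[\tau/2,\tau]$ that are congruent to $e$ modulo $2^j$ all lie in $\grid$, and they form a set $Z$ as in Lemma~\ref{lem:norming}. That lemma and the monotonicity of $a_\tau$ prove the claim.

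Since $a_\tau(x)\geq1-c$, we conclude that $|R_\tau u|\leq(2\delta+\frac1{2\kappa})a_\tau$ for all $\tau\geq1$. Theorem~\ref{thm:stability} gives $1\leq2\kappa\delta+\frac12$, that is, $1\leq4\kappa\delta$.
\end{proof}

\subsection{Sampling Times}

For $N\geq0$ we define a distribution $\rho_N$ on $\{0,\ldots,N\}$. Let $\ell=1+\lceil\log_2(N+1)\rceil$. Choose $j$ uniformly from $\{0,\ldots,\ell-1\}$, and then $s$ uniformly from $\{0,\ldots,\min(2^j-1,N)\}$. Output $s$ or $N-s$ with equal probability. We can sample from $\rho_N$ and evaluate it in $O(\ell)$ time. Considering the smallest $j$ with $2^j>\min(t,N-t)$ shows that
\begin{equation}
\label{eq:rho}
\rho_N(t)\geq\frac1{4\ell\,(1+\min(t,N-t))}.
\end{equation}
If $t$ is drawn from $\rho_N$, then $f(t)/\rho_N(t)$ is an unbiased estimate of $\sum_sf(s)$. For nonnegative tame sequences it is never much larger than its mean.

\begin{lemma}
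\label{lem:sampling}
For $K\geq1$, $N\geq0$ and $\eta\in(0,1)$ there is a number $1\leq\Gamma=O(\log^3(K(N+2)/\eta))$ such that every nonnegative $K$-tame $f$ on $\{0,\ldots,N\}$ satisfies, for all $t$,
\[
\frac{f(t)}{\rho_N(t)}\leq\Gamma\sum_{s=0}^Nf(s)+\eta.
\]
\end{lemma}

\begin{proof}
By reflection, assume $t\leq N/2$. Put $F=\sum_sf(s)$ and $d=\lceil\log_3(8\ell(N+1)K/\eta)\rceil$. We claim that
\[
f(t)\leq\frac{128d^2}{1+t}F+2K3^{-d}.
\]
If $t<16d^2$, this follows from $f(t)\leq F$. Otherwise let $h=\lfloor t/(16d^2)\rfloor\geq t/(32d^2)$. There are $h$ residue classes modulo $2h$ with the parity of $t$. Each of them meets $[t/2,t]$ in a set $Z$ as in Lemma~\ref{lem:norming}. These sets are disjoint, so on one of them $f$ is at most $F/h\leq64d^2F/(1+t)$. Lemma~\ref{lem:norming} now gives the claim. Combining it with~\eqref{eq:rho} proves the lemma with $\Gamma=512\ell d^2$.
\end{proof}

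\section{Sketching Sums of Squares}
\label{sec:sketch}

In this section we prove Lemmas~\ref{lem:products} and~\ref{lem:embed}. As in~\cite{SS11}, we estimate many sums of squares at once by multiplying with a vector of random signs. We combine this with the sampling of times from Lemma~\ref{lem:sampling}. Each sample needs at most two multiplications by a power of $P$ or $P^\top$, and by Lemma~\ref{lem:powers} each of these takes nearly-linear time.

\subsection{Products with the Multiscale Matrices}

\begin{proof}[Proof of Lemma~\ref{lem:products}]
By scaling, assume $\norm{u}_1=1$. Let $C$ be $A_\tau$ or $B_\tau$; we estimate both $Cu$ and $C^\top u$.

\emph{Step 1: a factorization.} We write $C$ as a sum of terms $H_i=J_i(F_i\circ F_i)$, where $J_i\geq0$ and both $J_i$ and $F_i$ are easy to apply. For $A_\tau$ the index is $i=t\in\{0,\ldots,\tau-1\}$, with $J_t=c^tI$ and $F_t=P^t$.

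For $B_\tau$, call an ordered pair $(v,y)$ with $P(v,y)>0$ an \emph{arc}. Define a map $\nabla$ from functions on vertices to functions on arcs, and a map $\Out$ in the other direction, by
\[
(\nabla f)(v,y)=\sqrt{P(v,y)}\,\big(f(y)-(Pf)(v)\big),\qquad(\Out h)(v)=\sum_yh(v,y).
\]
Both maps and their transposes can be applied in $O(m)$ time. For any $f$, the sequence $(P^{\tau-s}f)(X_s)$, $0\leq s\leq\tau$, is a martingale. Its increments are orthogonal, so
\[
\Var_x[f(X_\tau)]=\sum_{s=0}^{\tau-1}\Big(P^s\Out\big[(\nabla P^{\tau-1-s}f)^2\big]\Big)(x).
\]
Taking $f=P^t(\cdot,z)$ shows that $B_\tau$ has the required form with $i=(s,t)$, where $0\leq s<\tau$ and $t\geq0$, and
\[
J_{s,t}=c^{\tau+t}P^s\Out,\qquad F_{s,t}=\nabla P^{\tau-1-s+t}.
\]
We drop the terms with $t>N$, where $N$ is the smallest integer with $c^N/(1-c)\leq\eta/3$. This decreases each entry of $B_\tau$ by at most $\eta/3$. In both cases let $C'\leq C$ be the sum of the retained terms.

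\emph{Step 2: sampling a term.} For $A_\tau$, let $\rho=\rho_{\tau-1}$. For $B_\tau$, let $\rho(s,t)=\rho_{\tau-1}(s)\rho_N(t)$. We claim that for some $\Lambda\geq1$, polylogarithmic in $nU\tau/((1-c)\eta)$,
\begin{equation}
\label{eq:termbound}
H_i(x,z)/\rho(i)\leq\Lambda\,C'(x,z)+\eta/3\qquad\text{for all }i,x,z.
\end{equation}
For $A_\tau$ this is Lemma~\ref{lem:sampling}, because $c^tP^t(x,z)^2$ is $nU$-tame. For $B_\tau$, fix $x,z$ and write
\[
f(s,t)=H_{s,t}(x,z)=c^{\tau+t}\sum_{v,y}P^s(x,v)P(v,y)\big(P^{\tau-1-s+t}(y,z)-P^{\tau-s+t}(v,z)\big)^2.
\]
With $K=4n(nU)^{3/2}$, this is $K$-tame in $s\in\{0,\ldots,\tau-1\}$ for each fixed $t$, and $K$-tame in $t\in\{0,\ldots,N\}$ for each fixed $s$. In particular, $\sum_sf(s,t)$ is $\tau K$-tame in $t$. We apply Lemma~\ref{lem:sampling} with an error parameter $\eta'$, first in $s$ and then in $t$. With $\Gamma$ the larger of the two constants, this gives
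\[
\frac{f(s,t)}{\rho(s,t)}\leq\frac{\Gamma\sum_{s'}f(s',t)+\eta'}{\rho_N(t)}\leq\Gamma^2C'(x,z)+\Gamma\eta'+\frac{\eta'}{\rho_N(t)}.
\]
By~\eqref{eq:rho}, an inverse-polynomially small $\eta'$ makes the last two terms total at most $\eta/3$. This proves~\eqref{eq:termbound}.

\emph{Step 3: the estimators.} Draw $i$ from $\rho$ and an independent vector $\xi$ of uniform signs of the appropriate length. Put
\[
Z=\frac1{\rho(i)}\,J_i\Big[\big(F_i(\sqrt u\circ\xi)\big)^2\Big],\qquad
Z'=\frac1{\rho(i)}\Big(F_i^\top\big(\sqrt{J_i^\top u}\circ\xi\big)\Big)^2.
\]
Conditioned on $i$, their means are $H_iu/\rho(i)$ and $H_i^\top u/\rho(i)$. Hence $\E Z=C'u$ and $\E Z'=C'^\top u$.

Conditioned on $i$, each coordinate of $Z$ is a nonnegative combination of squares of linear forms in $\xi$. By the triangle inequality, its subexponential norm is at most a constant times its conditional mean. By~\eqref{eq:termbound}, this is $O(\Lambda(C'u)(x)+\eta/3)$ in coordinate $x$. The bound does not depend on $i$, so it also holds without the conditioning.

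By Bernstein's inequality, with probability $1-p/2$ the average of $O(\Lambda^2\gamma^{-2}\log(n/p))$ independent copies of $Z$ is within $\gamma\,C'u+(\eta/3)\one$ of $C'u$ in every coordinate. The same argument applies to $Z'$ and $C'^\top u$.

\emph{Step 4: inexact powers.} We apply the powers of $P$ and $P^\top$ using Lemma~\ref{lem:powers}, with total failure probability $p/2$. In computing $Z'$, we replace negative entries of the computed vector $J_i^\top u$ by zero before taking the square root. Each sample consists of a constant number of vector operations on entries bounded by a polynomial in $n,\tau,N$. Moreover $|\sqrt a-\sqrt b|\leq\sqrt{|a-b|}$ for $a,b\geq0$. So inverse-polynomial accuracy in Lemma~\ref{lem:powers} makes the error in each coordinate at most $\eta/3$.

Adding the truncation, sampling and numerical errors gives the stated guarantee. The running time is the number of samples times the cost of Lemma~\ref{lem:powers}.
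\end{proof}

\subsection{Constructing the Embedding}

\begin{proof}[Proof of Lemma~\ref{lem:embed}]
Let $N$ be the smallest integer with $2c^N\leq\eps(1-c)^2$. For $x\neq y$, define
\[
f(t)=\frac{c^t}2\sum_z\tilde\nu(z)\big(P^t(x,z)-P^t(y,z)\big)^2,\qquad F=\sum_{t=0}^Nf(t).
\]
Since $0\leq\tilde\nu(z)\leq2$, we have $0\leq f(t)\leq2c^t$. So the terms with $t>N$ sum to at most $\eps(1-c)\leq\eps D(x,y)$. By~\eqref{eq:Dsquares}, $F=(1\pm2\eps)D(x,y)$, and in particular $F\geq(1-c)/2$. The sequence $f$ is $4n^2U$-tame. Lemma~\ref{lem:sampling} with $\eta=(1-c)/2$ gives $f(t)/\rho_N(t)\leq2\Gamma F$, where $\Gamma=\Ot(1)$ does not depend on $x,y$.

Let $k=\Theta(\eps^{-2}\log n)$ and $b=\Theta(\Gamma^2\log(nk))$, with large enough constants. For $j\leq k$ and $i\leq b$, independently draw a time $t_{ji}$ from $\rho_N$ and a sign vector $\xi_{ji}$. Set
\[
\phi_x(j)=\frac1{\sqrt{kb}}\sum_{i=1}^b\Big(\frac{c^{t_{ji}}}{2\rho_N(t_{ji})}\Big)^{1/2}\Big(P^{t_{ji}}\big(\sqrt{\tilde\nu}\circ\xi_{ji}\big)\Big)(x).
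\]
This takes $kb$ applications of Lemma~\ref{lem:powers}, and so $\Ot(m\eps^{-2})$ time.

Conditioned on the times, the differences $\phi_x(j)-\phi_y(j)$ are independent linear forms in the signs. The $j$th has variance $\sigma_j^2/k$, where
\[
\sigma_j^2=\frac1b\sum_{i=1}^b\frac{f(t_{ji})}{\rho_N(t_{ji})}.
\]
The summands are independent, have mean $F$, and lie in $[0,2\Gamma F]$. By Bernstein's inequality, with high probability every $\sigma_j^2$ is at most $2F$ and $\frac1k\sum_j\sigma_j^2=(1\pm\eps)F$. Given such times, each $k(\phi_x(j)-\phi_y(j))^2$ has mean $\sigma_j^2$ and subexponential norm $O(F)$. Another application of Bernstein's inequality gives $\norm{\phi_x-\phi_y}_2^2=(1\pm2\eps)F$ with high probability.

We take a union bound over all pairs. Since $F\geq(1-c)/2$, computing the powers to inverse-polynomial accuracy adds only $\eps$ to the relative error.
\end{proof}

\begin{thebibliography}{99}
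\small
\bibitem{AF02} D.~Aldous and J.~A. Fill. \emph{Reversible Markov Chains and Random Walks on Graphs}. Unfinished monograph, 2002.
\bibitem{ALC17} B.~Allen, G.~Lippner, Y.-T. Chen, B.~Fotouhi, N.~Momeni, S.-T. Yau, and M.~A. Nowak. Evolutionary dynamics on any population structure. \emph{Nature}, 544, 2017. arXiv:1605.06530.
\bibitem{AHK12} S.~Arora, E.~Hazan, and S.~Kale. The multiplicative weights update method: a meta-algorithm and applications. \emph{Theory of Computing}, 8, 2012.
\bibitem{BK00} J.~van den Berg and H.~Kesten. Asymptotic density in a coalescing random walk model. \emph{Annals of Probability}, 28, 2000.
\bibitem{CRR96} A.~K. Chandra, P.~Raghavan, W.~L. Ruzzo, R.~Smolensky, and P.~Tiwari. The electrical resistance of a graph captures its commute and cover times. \emph{Computational Complexity}, 6, 1996.
\bibitem{CTW93} D.~Coppersmith, P.~Tetali, and P.~Winkler. Collisions among random walks on a graph. \emph{SIAM Journal on Discrete Mathematics}, 6, 1993.
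\bibitem{EZ64} H.~Ehlich and K.~Zeller. Schwankung von Polynomen zwischen Gitterpunkten. \emph{Mathematische Zeitschrift}, 86, 1964.
\bibitem{GPB18} M.~George, R.~Patel, and F.~Bullo. The meeting time of multiple random walks. arXiv preprint, 2018.
\bibitem{JW02} G.~Jeh and J.~Widom. SimRank: a measure of structural-context similarity. In \emph{KDD}, 2002.
\bibitem{KMS23} V.~Kanade, F.~Mallmann-Trenn, and T.~Sauerwald. On coalescence time in graphs: when is coalescing as fast as meeting? \emph{ACM Transactions on Algorithms}, 19, 2023.
\bibitem{Lig85} T.~M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.
\bibitem{MKK14} T.~Maehara, M.~Kusumoto, and K.~Kawarabayashi. Efficient SimRank computation via linearization. arXiv:1411.7228, 2014.
\bibitem{McA26} A.~McAvoy. Meeting times on graphs in near-cubic time. arXiv:2604.18872, 2026.
\bibitem{OSV12} L.~Orecchia, S.~Sachdeva, and N.~K. Vishnoi. Approximating the exponential, the Lanczos method and an $\tilde O(m)$-time spectral algorithm for balanced separator. In \emph{STOC}, 2012.
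\bibitem{SSV76} E.~B. Saff, A.~Sch\"onhage, and R.~S. Varga. Geometric convergence to $e^{-z}$ by rational functions with real poles. \emph{Numerische Mathematik}, 25, 1976.
\bibitem{She17} J.~Sherman. Generalized preconditioning and undirected minimum-cost flow. In \emph{SODA}, 2017.
\bibitem{SS11} D.~A. Spielman and N.~Srivastava. Graph sparsification by effective resistances. \emph{SIAM Journal on Computing}, 40, 2011.
\bibitem{ST14} D.~A. Spielman and S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. \emph{SIAM Journal on Matrix Analysis and Applications}, 35, 2014.
\bibitem{TX16} B.~Tian and X.~Xiao. SLING: a near-optimal index structure for SimRank. In \emph{SIGMOD}, 2016.
\bibitem{Ver18} R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\bibitem{WWY20} H.~Wang, Z.~Wei, Y.~Yuan, X.~Du, and J.-R. Wen. Exact single-source SimRank computation on large graphs. In \emph{SIGMOD}, 2020.
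\end{thebibliography}

\appendix

\section{Applying Powers of the Walk Matrix}
\label{sec:powers}

Orecchia, Sachdeva and Vishnoi~\cite{OSV12} used the rational approximations of~\cite{SSV76} to apply the exponential of a Laplacian in nearly-linear time. We need the discrete-time version of their result, and we include a proof.

\begin{lemma}
\label{lem:powers}
Given $v\in\R^V$, an integer $t\geq0$ and $\eta,p\in(0,1/2)$, we can compute $P^tv$ or $(P^\top)^tv$ to entrywise error $\eta\norm{v}_\infty$, with probability $1-p$, in time $m\log^{O(1)}(nU(t+2)/(\eta p))$.
\end{lemma}

\begin{proof}
Since $P^\top=\Deg P\Deg^{-1}$, it suffices to treat $P$. Let $k$ be an integer that is a large constant multiple of $\log(nU/\eta)$. If $t<k$, we multiply directly. Otherwise let $r=t/k\geq1$, and for $x\in[-1,1]$ put
\[
y(x)=1-\frac1{1+r(1-x)}\in[0,1),\qquad F(y)=\Big(1-\frac y{r(1-y)}\Big)^t.
\]
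Then $F(y(x))=x^t$.

On the complex disc $|y|\leq1/2$ we have $|F|\leq(1+1/r)^t\leq e^k$. So the $j$th Taylor coefficient of $F$ at zero has absolute value at most $e^k2^j$. Its Taylor polynomial $F_0$ of degree $3k$ therefore satisfies $|F-F_0|\leq(e/8)^k$ on $[0,1/4]$ and $|F_0|\leq2(8e)^k$ on $[0,1]$.

Let $\chi(y)=\Pr[\mathrm{Bin}(512k,y)\leq96k]$. This polynomial maps $[0,1]$ into $[0,1]$. By Hoeffding's inequality, $\chi\geq1-e^{-4k}$ on $[0,1/8]$ and $\chi\leq e^{-4k}$ on $[1/4,1]$. Put $q=\chi F_0$ and $x_+=\max(x,0)$.

If $y(x)\leq1/4$, then $x>0$. If $y(x)\geq1/8$, then $r(1-x)\geq1/7$, and so $x_+^t\leq e^{-k/7}$. Hence the error $|q(y(x))-x_+^t|$ is at most
\[
(e/8)^k+e^{-4k},\qquad(e/8)^k+e^{-k/7},\qquad2(8/e^3)^k+e^{-k/7}
\]
when $y(x)$ lies in $[0,\frac18]$, $[\frac18,\frac14]$ and $[\frac14,1]$, respectively. Each of these is at most $3e^{-k/7}$. It follows that $q(y(x))+(-1)^tq(y(-x))$ is within $6e^{-k/7}$ of $x^t$ on $[-1,1]$.

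The matrix $P$ is self-adjoint for the degree-weighted inner product, whose norm is within a factor $n\sqrt U$ of the $\ell_\infty$ norm. So it suffices to compute $q(y(P))v$ and $q(y(-P))v$. We have
\[
y(\pm P)=I-\big((1+r)\Deg\mp r\Adj\big)^{-1}\Deg.
\]
The matrices being inverted are symmetric and diagonally dominant, with eigenvalues in $[1,(1+2r)nU]$. The operators $y(\pm P)$ are contractions in the weighted norm, and $q$ has degree $O(k)$ and coefficients of size $e^{O(k)}$. Horner's rule therefore needs $O(k)$ linear system solves, each to relative error $e^{-O(k)}$.
\end{proof}

\section{Regression with Inexact Products}
\label{sec:regression}

Here we prove Lemma~\ref{lem:regression}. The method combines multiplicative weights with restarts, as in Sherman's framework of generalized preconditioning~\cite{She17}. We check that it tolerates errors in the products.

We use the following guarantee of the Hedge algorithm~\cite{AHK12}. Suppose there are $2n'$ experts with gains in $[-3,3]$, which may be chosen adaptively. After $O(\gamma^{-2}\log(2n'))$ rounds, the average gain of the best expert exceeds the algorithm's average expected gain by at most $\gamma$.

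\begin{proof}[Proof of Lemma~\ref{lem:regression}]
Put $\gamma=1/(16\bar\kappa)$. We maintain $h$ and $\sigma$ with $\norm{h-h^*}_\infty\leq\sigma$, starting from $h=0$ and $\sigma=1$. While $\sigma>\eps$, we halve $\sigma$ as follows.

Let $z^*=(h^*-h)/\sigma\in[-1,1]^n$. We have $\norm{h}_\infty\leq2$, and the products are $(\eps\gamma/2)$-accurate. So one product, applied to $h/2$, gives a vector $e$ within $\ell_\infty$ distance $\gamma$ of $(b-Rh)/\sigma=Rz^*$.

Run Hedge with one expert for each row and each sign. Its distribution in round $i$ defines a signed vector $q_i\in\R^{n'}$ with $\norm{q_i}_1\leq1$. Compute $y_i$ within $\ell_1$ distance $\gamma$ of $R^\top q_i$, and let $z_i=-\mathrm{sign}(y_i)$. This vector minimizes $y_i^\top z$ over $[-1,1]^n$, so
\[
q_i^\top Rz_i\leq y_i^\top z_i+\gamma\leq y_i^\top z^*+\gamma\leq q_i^\top Rz^*+2\gamma\leq q_i^\top e+3\gamma.
\]
Next compute $w_i$ within $\ell_\infty$ distance $\gamma$ of $Rz_i-e$, and give the two experts of row $j$ the gains $\pm w_i(j)$. The gains lie in $[-3,3]$, and the expected gain is $q_i^\top w_i\leq4\gamma$.

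After $O(\gamma^{-2}\log(2n'))$ rounds, the average of the vectors $w_i$ has $\ell_\infty$ norm at most $5\gamma$. The average $\bar z$ of the vectors $z_i$ therefore satisfies $\norm{R(\bar z-z^*)}_\infty\leq7\gamma$. It follows that $\norm{\bar z-z^*}_\infty\leq7\gamma\bar\kappa<1/2$. We replace $h$ by $h+\sigma\bar z$ and $\sigma$ by $\sigma/2$, which preserves the invariant. After $O(\log(1/\eps))$ such phases we have $\sigma\leq\eps$.
\end{proof}

\end{document}
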